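\documentclass[12pt]{article}
\usepackage[english]{babel}
\usepackage{latexsym,amsfonts,amssymb,amsmath,enumerate,amsthm}

\title{Contractive complementation and the loss of unconditional structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\epsilon=\varepsilon
\let\phi=\varphi
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\maketitle
\begin{abstract}
By a theorem of Kalton and Wood, a 1-complemented subspace of a complex
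Banach space with a 1-unconditional basis again has such a basis. We show
that even the isomorphic version of this theorem fails when
1-unconditionality is understood in the suppression sense. Over both scalar
fields we construct a uniformly convex space with a basis whose coordinate
projections are all contractive, and an averaging projection $Q$ with
$\|Q\|=\|I-Q\|=1$ whose kernel has no unconditional basis and is not
isomorphic to a Banach lattice. Given $\theta<1$, one can require in addition
that every multiplier with values in the convex hull of $1$ and
$\{z\colon |z|\leq\theta\}$ is contractive. For $\theta=1$ no such averaging
projection exists.
\end{abstract}
\vspace{4mm}
\begin{small}
\noindent
\textbf{M.S.C. (2020)}. Primary 46B15, 46B04; Secondary 46B42, 46B70.
\end{small}

\section{Introduction}\label{sec:1}
The range of a contractive projection tends to inherit the structure of the
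surrounding space. The classical instance is that a 1-complemented subspace
of an $L_p$ space is isometric to an $L_p$ space \cite{An}, and many others
are collected in the survey \cite{Ran}. For sequence spaces the most general
result of this kind is due to Kalton and Wood \cite{KW}: over the complex
field, the property of having a 1-unconditional basis passes to
1-complemented subspaces.

Over the real field the isometric statement is false \cite{Le,BFL}, and it
is an old question whether such subspaces still have an unconditional basis
with some constant \cite[Section 7.e]{Ran}. This question is one of the
motivations of the work of Lemmens, Randrianantoanina and van Gaans
\cite{LRG}. They answer it affirmatively for $\ell_p(\ell_q)$, with
$p,q\in(1,2)\cup(2,\infty)$, and for a class of smooth spaces in which all
contractive projections are averaging operators. Behind it lies the problem
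of whether contractivity is in itself enough to preserve unconditional
structure.

There are two customary ways to say that a basis is unconditional with
constant one. One may ask that all multipliers of modulus at most one are
contractive, or only that all coordinate projections are. In the second case
the basis is called 1-suppression unconditional. In this paper we settle the
question for the second notion, negatively and over both fields. Our main
result, Theorem~\ref{thm:main}, provides a uniformly convex and uniformly
smooth space with a 1-suppression unconditional basis, and a 1-complemented
subspace of it that is not isomorphic to any Banach lattice. The subspace is
very simple: it consists of the sequences that have sum zero on each member
of a partition of the integers into finite sets. The complementary averaging
projection is contractive as well.

The example can be taken up to the boundary of the 1-unconditional case. For
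any given $\theta<1$ we can arrange that all multipliers with values in
$[-\theta,1]$ are contractive, and similarly for complex scalars. We also
prove that for $\theta=1$ a subspace of this form always has an unconditional
basis. The real question for arbitrary contractive projections at $\theta=1$
is \emph{not} decided here.

The theorem implies that a complemented subspace of a space with an
unconditional basis need not have one. It also gives negative answers to the
separable complemented subspace problem for Banach lattices and to a
conjecture of Figiel, Johnson and Tzafriri \cite{FJT} on local unconditional
structure. These two are listed as open in the survey \cite{HT}, and a
non-separable 1-complemented subspace of a $C(K)$ space that is not isomorphic
to a lattice is given in \cite{HMST}. We recall an announcement by
A.~Acuaviva of counterexamples to these isomorphic questions, with
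projections of norm close to one. We have not been able to verify that
reference and do not use it, but we claim no priority for the isomorphic
consequences. Our concern is to make the projection and all coordinate
projections contractive \emph{at the same time}. This requires control of
their products of arbitrary length, which estimates of the form $1+\epsilon$
do not provide.

In Section~\ref{sec:3} we give a condition on a semigroup of Euclidean
contractions that suffices to produce a counterexample. In
Section~\ref{sec:4} we verify it for the hyperplane of mean zero vectors. The
main point is that a product of the relevant projections can mix coordinates
on essentially one scale only. A Fredholm index then detects the missing
dimension.

Several of the tools have a history. Random constructions of finite
dimensional spaces with few operators go back to Gluskin \cite{Gl}, and we
glue such spaces by means of exponents decreasing to $2$ in the manner of
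Szarek \cite{Sz}. The use of an index, in spaces whose operators are
essentially diagonal, is familiar from the work of Gowers and Maurey
\cite{GM}. Interpolation with a Hilbert space is used as by Pisier \cite{Pi},
and the passage from coordinate projections to more general multipliers
adapts Stein's proof of the analyticity of diffusion semigroups \cite{St}.

\section{Preliminaries}\label{sec:2}
The scalar field $\KK$ is $\RR$ or $\CC$, and $[n]=\{1,\ldots,n\}$. We write
$\|\cdot\|_p$ for the $\ell_p$ norm, $\ip{\cdot}{\cdot}$ for the standard inner
product, and $e_s$ for the unit vectors. Matrices carry the Euclidean operator
norm unless we say otherwise. The letters $\alpha$ and $\beta$ stand for finite
sequences of signs $\pm1$, and $\EE$ denotes the average over all their choices.

A \emph{multiplier} on a space with a basis $(e_i)$ is an operator
$\sum x_ie_i\mapsto\sum d_ix_ie_i$. It is a \emph{coordinate projection} if all
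$d_i\in\{0,1\}$, and a \emph{sign change} if all $d_i\in\{-1,1\}$.

\begin{definition}\label{def:gamma}
For $0\leq\theta\leq1$ let $\Gamma_\theta$ be the convex hull of $1$ and
$\{z\in\KK\colon|z|\leq\theta\}$. A basis is
\emph{$\Gamma_\theta$-unconditional} if every multiplier with values in
$\Gamma_\theta$ is contractive.
\end{definition}
Thus $\theta=0$ gives the 1-suppression unconditional bases and $\theta=1$ the
1-unconditional ones. In the real case $\Gamma_\theta=[-\theta,1]$. By an
\emph{averaging projection} we always mean the operator associated with a
partition of the index set into finite blocks, which replaces each coordinate
by the arithmetic mean of the coordinates in its block.

A Banach space has \emph{DPR local unconditional structure} if there is a
constant $C$ such that every finite dimensional subspace is contained in a
finite dimensional subspace with a basis whose sign changes have norm at most
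$C$. This is an isomorphic invariant. Every Banach lattice has it (see
\cite{DPR} or \cite[Chapter 17]{DJT}; the complex case follows by
complexification), and hence so does every space with an unconditional basis.

We use the complex interpolation method for finite dimensional spaces only.
We need the interpolation inequality for operator norms, the duality theorem,
and the isometric formula
$[L_{p_0}(A_0),L_{p_1}(A_1)]_\sigma=L_p([A_0,A_1]_\sigma)$, where
$1/p=(1-\sigma)/p_0+\sigma/p_1$, over finite sets; see
\cite[Chapters 4 and 5]{BeL}.

\begin{lemma}\label{lem:interp}
Let $H$ be $\CC^N$ with the Euclidean norm, let $Z$ be $\CC^N$ with any norm,
and let $X=[H,Z]_\sigma$, where $0<\sigma\leq1/3$. Put $q=2/(1-\sigma)$.
\begin{enumerate}[(a)]
\item The moduli of convexity of $X$ and $X^*$ are bounded below by a positive
function that does not depend on $N$, $Z$ or $\sigma$.
\item For all finite sequences in $X$ we have
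$(\sum_i\|x_i\|^q)^{1/q}\leq(\EE\|\sum_i\alpha_ix_i\|^2)^{1/2}$.
\item For each $\theta<1$ there is $\sigma(\theta)>0$ with the following
property. If $\sigma\leq\sigma(\theta)$ and all coordinate projections are
contractive on $Z$, then the unit vectors are $\Gamma_\theta$-unconditional
in $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
The map $(x,y)\mapsto\frac12(x+y,x-y)$ has norm $2^{-1/2}$ on $\ell_2^2(H)$ and
norm $1$ on $\ell_\infty^2(Z)$. Hence
$\|\frac{x+y}2\|^q+\|\frac{x-y}2\|^q\leq1$ for unit vectors of $X$. As
$2\leq q\leq3$ and $X^*=[H,Z^*]_\sigma$, this proves (a). For (b), interpolate
the map $f\mapsto(\EE\,\alpha_if)_i$, which is contractive from $L_2(H)$ to
$\ell_2(H)$ and from $L_2(Z)$ to $\ell_\infty(Z)$.

To prove (c), write a non-zero $z\in\Gamma_\theta$ as $z=1-t+tv$, with
$0\leq t\leq1$ and $|v|\leq\theta$. Then $|\arg z|\leq\pi|1-z|\leq2\pi t$ and
$-\log|z|\geq1-|z|\geq(1-\theta)t$. Thus $z=\exp(-ae^{i\phi})$, with $a\geq0$ and
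$|\phi|\leq\phi_0:=\arctan(2\pi/(1-\theta))$. Put
$\sigma(\theta)=1-2\phi_0/\pi$. For $\sigma\leq\sigma(\theta)$ the entire function
\[
z(w)=\exp\big(-a\exp(i\phi(1-w)/(1-\sigma))\big)
\]
has modulus at most $1$ for $0\leq\mathrm{Re}\,w\leq1$, has values in $[0,1]$
for $\mathrm{Re}\,w=1$, and satisfies $z(\sigma)=z$. For $z=0$ take $z(w)=0$.
Applying this to every entry of a multiplier $M$ with values in $\Gamma_\theta$,
we get a bounded analytic family $M(w)$ on the strip, with $M(\sigma)=M$. On the
left boundary line it is contractive on $H$. On the right one it consists of
convex combinations of coordinate projections, so it is contractive on $Z$.
Multiplication by $M(w)$ therefore does not increase the norm of the analytic
functions that define $X$, and $\|M\|\leq1$ on $X$.
\end{proof}

\section{Semigroups of contractions and unconditional bases}\label{sec:3}
We now introduce a finite dimensional condition, which involves only the
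Euclidean norm, and show how it leads to an infinite dimensional example.

\begin{definition}\label{def:split}
A \emph{system} is a pair $(P,\cS)$, where $\cS$ is a semigroup of real
$n\times n$ matrices of norm at most $1$ that contains all coordinate
projections (including $I$), and $P\in\cS$ is a non-zero projection. For
$x,y\in\CC^n$ put
\[
\rho(x,y)=\sup_{A\in\cS}|\ip{Ax}{y}|.
\]
Let $C\geq1$ and $0<\sigma<1$. A complex matrix $T$ is
\emph{$(C,\sigma)$-dominated} if $|\ip{Tx}{y}|\leq C\rho(x,y)^\sigma$ for all
$x,y$ in the Euclidean unit ball of $\RR^n$. The system
\emph{$(C,\sigma)$-splits} if $P=t_1+\cdots+t_r$, where the $t_j$ are complex
matrices of rank one, $t_it_j=\delta_{ij}t_j$, and $\sum_j\alpha_jt_j$ is
$(C,\sigma)$-dominated for every choice of signs.
\end{definition}
Note that $\rho$ is a seminorm in each variable, that
$|\ip xy|\leq\rho(x,y)\leq\|x\|_2\|y\|_2$, and that $\rho(Ax,y)\leq\rho(x,y)$ for
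$A\in\cS$. A $(C,\sigma)$-dominated matrix has norm at most $2C$.

\begin{theorem}\label{thm:transfer}
For $m\geq1$ let $(P_m,\cS_m)$ be a system of $n_m\times n_m$ matrices that does
not $(m,3^{-m})$-split. Then there are integers $K_m$ and norms on
$X_m=(\KK^{n_m})^{K_m}$ such that $X=(\sum_mX_m)_{\ell_2}$ has the following
properties.
\begin{enumerate}[(i)]
\item Every operator that acts on each copy of $\KK^{n_m}$ by a member of
$\cS_m$, which may depend on the copy, is contractive.
\item The range $Y$ of the projection $\mathbf P$ that acts on each copy by $P_m$
fails DPR local unconditional structure.
\item For each $\theta<1$ there is an equivalent uniformly convex and uniformly
smooth norm on $X$ for which (i) holds and the unit vectors are
$\Gamma_\theta$-unconditional.
\end{enumerate}
\end{theorem}

We shall choose the norm of $X_m$ so that, on average over the copies, every
operator is block diagonal with dominated blocks. An unconditional basis then
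induces a splitting on one of the copies. The proof uses three lemmas.

\begin{lemma}\label{lem:families}
Let $L\geq1$, $M\geq5$ and $0<\delta<1$. For all sufficiently large $K$ there are
pairwise disjoint families $\cF_1,\ldots,\cF_L$ of $M$-element subsets of $[K]$,
with union $\cF$, such that:
\begin{enumerate}[(a)]
\item distinct members of $\cF$ have at most $4$ common points;
\item every $G\subset[K]$ with $|G|\geq\delta K$ contains a member of each
$\cF_l$;
\item if $|G|\geq\delta K$ and $\pi\colon G\to[K]\setminus G$ is injective, then
there is $F\in\cF_1$ with $F\subset G$ and $|\pi(F)\cap F'|\leq4$ for all
$F'\in\cF$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $LK^2$ sets $F_i$ of size $M$ independently and uniformly, and allot
$K^2$ of them to each family. Constants below do not depend on $K$. A random set
meets a given $M$-element set in at least $5$ points with probability
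$O(K^{-5})$. So, with probability tending to $1$, we have $|F_i\cap F_j|\leq4$
whenever $i\neq j$. By Chernoff's inequality and a union bound over at most $2^K$
sets, there is $c>0$ such that, with probability tending to $1$, every $G$ as in
(b) contains at least $cK^2$ members of each family.

Given $(G,\pi)$ as in (c), call a pair $(i,j)$ \emph{linked} if $F_i\subset G$
and $|\pi(F_i)\cap F_j|\geq5$. This forces $i\neq j$ and has probability
$O(K^{-5})$. Pairs without common indices are independent, and there are
$O(K^4)$ pairs. Hence the probability that there are $2K$ linked pairs with
$4K$ distinct indices is at most $(c'/K)^{2K}$. There are at most $(K+1)^K$
choices of $(G,\pi)$, so with probability tending to $1$ this occurs for none of
them.

Fix an outcome with these three properties, and fix $(G,\pi)$. A maximal
collection of disjoint linked pairs gives a set of at most $4K$ indices that
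meets every linked pair. By (a), for each $j$ there are at most $\binom M5$
indices $i$ such that $(i,j)$ is linked. So at most $4K(1+\binom M5)$ indices
occur first in a linked pair. For large $K$ this is less than $cK^2$, and (c)
follows.
\end{proof}

For $x\in(\CC^n)^K$ we denote the components by $x(k)$. We write $J_k$ for the
inclusion of the $k$th copy of $\CC^n$, and $T_{kl}=J_k^*TJ_l$ for the blocks of
an operator $T$.

\begin{lemma}\label{lem:block}
Let $(P,\cS)$ be a system, $0<\sigma\leq1/3$ and $\epsilon>0$. Define $2<p<q$ by
$1/p=1/2-\sigma/4$ and $1/q=1/2-\sigma/2$. For all sufficiently large $K$ there
is a conjugation invariant norm $Z$ on $H=\ell_2^K(\ell_2^n)$, for which block
diagonal operators with blocks in $\cS$ are contractive, such that
$X=[H,Z]_\sigma$ satisfies
\begin{equation}\label{eq:pq}
\Big(\sum_k\|x(k)\|_2^q\Big)^{1/q}\leq\|x\|_X\leq
\Big(\sum_k\|x(k)\|_2^p\Big)^{1/p},
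\end{equation}
and every contraction $T$ on $X$ has the following properties:
\begin{enumerate}[(a)]
\item $\sum_{k\neq l}\|T_{kl}\|^2\leq\epsilon K$;
\item for all but at most $\epsilon K$ indices $k$, we have
$|\ip{T_{kk}x}{y}|\leq\rho(x,y)^\sigma+\epsilon$ for all $x,y$ in the unit ball
of $\RR^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p'<2$ be the exponent conjugate to $p$. Choose $0<\tau<1$ with
$n^2\tau^{2-p'}\leq\epsilon/2$ and $3\tau+(2\tau)^\sigma\leq\epsilon$. Let $\cN$
be a finite $\tau$-net in the unit ball of $\RR^n$, and put $b=(n/\tau)^q$. Choose
$0<\delta<1$ and $M\geq5$ such that
\[
n^2(2b+1)\delta\leq\epsilon/2,\qquad|\cN|^2\delta\leq\epsilon,\qquad
(4/M)^{\sigma/4}\leq\tau.
\]
Let $\nu_1=\|\cdot\|_2$, and let $\nu_2,\ldots,\nu_L$ be the seminorms
$\rho(\cdot,y)$, $y\in\cN$. With the families of Lemma~\ref{lem:families}, define
\[
\|x\|_Z=\max\Big\{\max_k\|x(k)\|_2,\ \max_{l\leq L}\max_{F\in\cF_l}
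\Big(\sum_{k\in F}\nu_l(x(k))^4\Big)^{1/4}\Big\}.
\]
Each $\nu_l$ is conjugation invariant and is not increased by $\cS$, so $Z$ has
the asserted invariance properties. It lies between the norms of
$\ell_\infty^K(\ell_2^n)$ and $\ell_4^K(\ell_2^n)$, which gives (\ref{eq:pq}).

Let $F\in\cF_l$, and for $k\in F$ let $y_k$ satisfy
$|\ip{\cdot}{y_k}|\leq\nu_l$. The functional
$z\mapsto\sum_{k\in F}\ip{z(k)}{y_k}$ has norm at most $M^{1/2}$ on $H$ and at
most $M^{3/4}$ on $Z$. Since the $y_k$ may be multiplied by unimodular scalars,
\[
\sum_{k\in F}|\ip{z(k)}{y_k}|\leq M^{1/2+\sigma/4}\|z\|_X .
\]
Let $\pi\colon F\to[K]$ be injective, let $\|v_k\|_2\leq1$, and put
$v=\sum_{k\in F}J_{\pi(k)}v_k$ and $v^\alpha=\sum_{k\in F}\alpha_kJ_{\pi(k)}v_k$.
Then $\|v^\alpha\|_X\leq M^{(1-\sigma)/2}\|v\|_Z^\sigma$ and
$T_{k\pi(k)}v_k=\EE\,\alpha_k(Tv^\alpha)(k)$. Taking $z=Tv^\alpha$ and averaging,
we obtain
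\begin{equation}\label{eq:test}
\frac1M\sum_{k\in F}|\ip{T_{k\pi(k)}v_k}{y_k}|\leq
\big(M^{-1/4}\|v\|_Z\big)^\sigma .
\end{equation}

We prove (a). By (\ref{eq:pq}), every block of $T$ has norm at most $1$, and
for each $s$ we have $\sum_l\|T_{kl}^*e_s\|_2^{p'}\leq1$ and
$\sum_k\|T_{kl}e_s\|_2^q\leq1$. Hence
\begin{equation}\label{eq:rows}
\sum_l\|T_{kl}\|^{p'}\leq n^2\qquad\mbox{and}\qquad\sum_k\|T_{kl}\|^q\leq n^q.
\end{equation}
Let $G_0$ be the set of those $k$ for which one can choose $\pi(k)\neq k$ with
$\|T_{k\pi(k)}\|>\tau$. By (\ref{eq:rows}) the map $\pi$ is at most $b$-to-one.
Join distinct $k,k'\in G_0$ if $\pi(k)=\pi(k')$, $\pi(k)=k'$ or $\pi(k')=k$. This
graph has degrees at most $2b$, so it has an independent set $G$ with
$|G|\geq|G_0|/(2b+1)$. Suppose that $|G|\geq\delta K$. Take $F$ from
Lemma~\ref{lem:families}(c), and unit vectors $v_k,y_k$ at which $T_{k\pi(k)}$
attains its norm. Then $\|v\|_Z\leq4^{1/4}$, and (\ref{eq:test}) gives
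$\tau<(4/M)^{\sigma/4}$, which is false. Therefore $|G_0|\leq(2b+1)\delta K$, and
by (\ref{eq:rows}),
\[
\sum_{k\neq l}\|T_{kl}\|^2\leq n^2|G_0|+n^2\tau^{2-p'}K\leq\epsilon K.
\]

For (b), fix $x,y\in\cN$ and let $\nu_l=\rho(\cdot,y)$. For $F\in\cF_l$ apply
(\ref{eq:test}) with $\pi(k)=k$, $v_k=x$ and $y_k=y$. By
Lemma~\ref{lem:families}(a) we have
$\|v\|_Z\leq\max\{4^{1/4},M^{1/4}\rho(x,y)\}$. So the set of $k$ with
$|\ip{T_{kk}x}{y}|>\rho(x,y)^\sigma+\tau$ contains no member of $\cF_l$, and has
fewer than $\delta K$ elements. Discard these $|\cN|^2$ sets. For the remaining
$k$ and arbitrary $x,y$ in the unit ball, approximation from $\cN$ yields
$|\ip{T_{kk}x}{y}|\leq(\rho(x,y)+2\tau)^\sigma+3\tau
\leq\rho(x,y)^\sigma+\epsilon$.
\end{proof}

The last lemma turns approximate splittings into exact ones. Given a system and
$(C,\sigma)$, let $\Delta(T)\geq0$ be the supremum of
$|\ip{Tx}{y}|-C\rho(x,y)^\sigma$ over all $x,y$ in the unit ball of $\RR^n$.

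\begin{lemma}\label{lem:compact}
Suppose that $(P,\cS)$ does not $(C,\sigma)$-split. Then there is $\gamma>0$ with
the following property. If $(t_j)$ is a finite family of matrices of rank at most
one, and $u(\alpha)=\sum_j\alpha_jt_j$ has norm at most $C$ for all $\alpha$, then
\[
\EE\Big(\|u(\alpha)u(\beta)-u(\alpha\beta)\|+\|u(\alpha)^2-P\|
+\Delta(u(\alpha))\Big)>\gamma .
\]
\end{lemma}
\begin{proof}
Suppose that the expectation tends to $0$ along a sequence of families. The
integrands are uniformly bounded, so their second moments also tend to $0$. In
terms of the Hilbert--Schmidt norm, orthogonality gives
\[
\sum_{i,j}\|t_it_j-\delta_{ij}t_j\|_{HS}^2\to0\qquad\mbox{and}\qquad
\sum_j\|t_j\|_{HS}^2\leq nC^2 .
\]
If $\|t_j\|_{HS}\leq1/2$, then $\|t_j\|_{HS}\leq2\|t_j^2-t_j\|_{HS}$. The total
contribution of such terms to $u(\alpha)$ thus tends to $0$ in mean square. There
are at most $4nC^2$ other terms. Along a subsequence their number is constant
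and they converge to matrices $\tilde t_j$ of rank one with
$\tilde t_i\tilde t_j=\delta_{ij}\tilde t_j$. As $\Delta$ is Lipschitz, we get
$\Delta(\sum_j\alpha_j\tilde t_j)=0$ and
$\sum_j\tilde t_j=(\sum_j\alpha_j\tilde t_j)^2=P$ for each of the finitely many
choices of signs. This is a splitting, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transfer}]
Assume first that $\KK=\CC$. Let $p_m$ and $q_m$ be the exponents that correspond
to $\sigma_m=3^{-m}$, and note that $q_{m+1}<p_m$. Let $\gamma_m$ be given by
Lemma~\ref{lem:compact} for the $m$th system and $(C,\sigma)=(m,\sigma_m)$, and put
$\epsilon_m=\gamma_m/(6m^2)$. Suppose that $X_1,\ldots,X_{m-1}$ have been chosen,
and let $c_m\geq1$ bound their Banach--Mazur distances to Euclidean spaces. Choose
$X_m$ by Lemma~\ref{lem:block}, with parameters $\sigma_m$ and $\epsilon_m$, taking
$K_m$ so large that
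\[
n_mc_mK_m^{1/p_m-1/q_{m+1}}\leq\epsilon_m .
\]

Property (i) follows by interpolation. For (iii), replace the norms of the
finitely many $X_m$ with $\sigma_m>\sigma(\theta)$ by the Euclidean norm. Then apply
Lemma~\ref{lem:interp}(a) and (c), together with Day's theorem \cite{Day} that an
$\ell_2$-sum of spaces with a common modulus of convexity is uniformly convex.

To prove (ii), fix $m$, put $K=K_m$ and $r=q_{m+1}$, and let $R$ be the natural
projection of $X$ onto $X_m$. By Lemma~\ref{lem:interp}(b) and Minkowski's
inequality, we have $(\sum\|z_k\|^r)^{1/r}\leq
c_m(\EE\|\sum\alpha_kz_k\|^2)^{1/2}$ in $\ker R$. Let $B\colon X_m\to\ker R$ be an
operator. Taking $z_k=BJ_ke_s$ and using (\ref{eq:pq}), we find that
$(\sum_k\|BJ_ke_s\|^r)^{1/r}\leq c_mK^{1/p_m}\|B\|$. H\"older's inequality and
summation over $s$ give
\begin{equation}\label{eq:escape}
\frac1K\sum_k\|BJ_k\|\leq\epsilon_m\|B\| .
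\end{equation}

Suppose that $\mathbf PX_m\subset E\subset Y$, where $E$ is finite dimensional and
has a basis whose sign changes $U_\alpha$ have norm at most $m$. Since
$RY=\mathbf PX_m$, the space $E$ is invariant under $R$. Define operators with
domain $X_m$ by
\[
T(\alpha)=RU_\alpha\mathbf P\qquad\mbox{and}\qquad
B(\alpha)=(I-R)U_\alpha\mathbf P.
\]
They have norm at most $m$, and
$T(\alpha\beta)=T(\alpha)T(\beta)+RU_\alpha B(\beta)$. Put
$u_k(\alpha)=T(\alpha)_{kk}$. Each $u_k$ has the form considered in
Lemma~\ref{lem:compact}, with $C=m$, and $u_k(1,\ldots,1)=P_m$. Moreover,
\[
\|u_k(\alpha\beta)-u_k(\alpha)u_k(\beta)\|\leq
\sum_{l\neq k}\|T(\alpha)_{kl}\|\,\|T(\beta)_{lk}\|+m\|B(\beta)J_k\| .
\]
By Lemma~\ref{lem:block}(a), the Cauchy--Schwarz inequality and
(\ref{eq:escape}), the average of the right hand side over $k$ is at most
$2m^2\epsilon_m$. This holds for all $\alpha$ and $\beta$, and in particular for
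$\beta=\alpha$. By Lemma~\ref{lem:block}(b), the average of $\Delta(u_k(\alpha))$
over $k$ is at most $2m\epsilon_m$. Thus for some $k$ the expectation in
Lemma~\ref{lem:compact} is at most $6m^2\epsilon_m=\gamma_m$, which is impossible.
As $m$ was arbitrary, (ii) follows.

For $\KK=\RR$ take the real vectors of $X$. Properties (i) and (iii) are
inherited. Conjugation is an isometry of $X$, so real and imaginary parts do not
increase the norm. If a real subspace $E$ has a basis whose sign changes have norm
at most $C$, then on $E+iE$ they have norm at most $2C$. Hence (ii) is inherited
too.
\end{proof}

\section{The hyperplane of mean zero vectors}\label{sec:4}
Let $Q=Q_n$ be the $n\times n$ matrix with all entries $1/n$, and let
$P=P_n=I-Q$. Let $\cS_n$ be the semigroup generated by $P$, $Q$ and the coordinate
projections, and let $\rho_n$ be the associated function. We write $\one$ for the
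vector with all coordinates $1$. The aim of this section is to prove the
following result.

\begin{theorem}\label{thm:nosplit}
For every $C\geq1$ and $0<\sigma<1$, there are only finitely many $n$ for which the
system $(P_n,\cS_n)$ $(C,\sigma)$-splits.
\end{theorem}

\subsection{Long products}
A \emph{word} is an expression $A=PD_mP\cdots PD_1P$, where the \emph{letters}
$D_k$ are coordinate projections. We put $D_A=D_m\cdots D_1$, and say that $s$
\emph{survives} if $D_Ae_s=e_s$. Products and transposes of words are words.
Given a real vector $x$, put $x_0=Px$ and
\[
x_k=PD_kx_{k-1}=D_kx_{k-1}+c_k\one,\qquad a_k=c_{k+1}+\cdots+c_m,\qquad
z_k=x_k+a_k\one .
\]
Then $z_k$ has mean $a_k$, and $z_m=x_m=Ax$. Since
$z_k=D_kx_{k-1}+a_{k-1}\one$, we have the simple rule
\begin{equation}\label{eq:rule}
z_k(s)=\begin{cases}z_{k-1}(s)&\mbox{if }D_ke_s=e_s,\\
a_{k-1}&\mbox{if }D_ke_s=0.\end{cases}
\end{equation}
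So at every step some coordinates are replaced by the current mean.

\begin{lemma}\label{lem:l1}
\begin{enumerate}[(a)]
\item Every word has norm at most $2$, and every member of $\cS_n$ has norm at
most $4$, on both $\ell_1^n$ and $\ell_\infty^n$. A product of generators in which
$Q$ occurs has entries of modulus at most $4/n$.
\item Let $1\leq N\leq n$. If a word $A$ has one letter, or has at least $N$
survivors, then the entries of $A-D_A$ have modulus at most $5/N$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $Qx=0$, then $PDx=Dx+Q(I-D)x$, so that $\|PDx\|_1\leq\|x\|_1$. As $P$ has norm
at most $2$ on $\ell_1^n$, so does every word. Transposition gives the bound on
$\ell_\infty^n$. A product without $Q$ is a coordinate projection or has the form
$D'AD''$, with $A$ a word and $D',D''$ coordinate projections. For $B\in\cS_n$ we
have $QBQ=\mu Q$ with $|\mu|\leq1$. So every other product equals $\mu B'QB''$,
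where $|\mu|\leq1$ and $B',B''$ do not involve $Q$. This proves (a).

The entries of $PDP-D=QDQ-QD-DQ$ have modulus at most $3/n$. Suppose now that $A$
has at least $N$ survivors, and take $x=e_t$. On the survivors $x_m-x_k$ equals
$a_k$, and $\|x_m-x_k\|_1\leq4$. Hence $|a_k|\leq4/N$ for all $k$. By
(\ref{eq:rule}), the number $(Ae_t)(s)$ equals $e_t(s)-1/n+a_0$ if $s$ survives,
and equals one of the $a_k$ otherwise.
\end{proof}

The next lemma says that a word that touches almost all coordinates loses a fixed
proportion of the Euclidean norm of a spread out vector, however small its
individual steps are.

\begin{lemma}\label{lem:loss}
For every word $A$ and every $x\in\RR^n$,
\[
97\|Ax\|_2^2\leq96\|x\|_2^2+\|D_AAx\|_2^2 .
\]
\end{lemma}
\begin{proof}
The numbers $E_k=\|x_k\|_2^2=\sum_s(z_k(s)-a_k)^2$ are non-increasing. Suppose that
$k<l$ and that $a_l\leq a_j\leq a_k$ for $k\leq j\leq l$. Put $h=a_k-a_l$ and
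$W=\{s\colon a_l\leq z_l(s)\leq a_k\}$. By (\ref{eq:rule}), $z_k=z_l$ outside $W$.
Hence
\[
E_k\geq\sum_{s\notin W}(z_l(s)-a_k)^2=E_l+nh^2-\sum_{s\in W}(a_k-z_l(s))^2 .
\]
Since $h^2-(h-u)^2\geq u^2$ for $0\leq u\leq h$, it follows that
\begin{equation}\label{eq:drop}
E_k-E_l\geq\sum_s\min\{h,(z_l(s)-a_l)_+\}^2 .
\end{equation}

For each integer $i$ with $2^i\leq\max_ka_k$, let $k_i$ be the last index with
$a_{k_i}\geq2^i$. Let $l_i$ be the first later index with $a_{l_i}<2^{i-1}$; it
exists because $a_m=0$. Then (\ref{eq:drop}) applies to $[k_i,l_i]$, with
$h>2^{i-1}$.

Let $s$ be a non-survivor with $v=z_m(s)>0$, say $2^i\leq v<2^{i+1}$. If $k$ is the
last index with $D_ke_s=0$, then $v=a_{k-1}$. Thus $k_i$ is defined and
$k\leq k_i+1\leq l_i$, so that $z_{l_i}(s)=v$. The term of $s$ in (\ref{eq:drop})
for the interval $[k_i,l_i]$ is therefore at least $4^{i-1}\geq v^2/16$.

We claim that a step $[j,j+1]$ lies in at most three \emph{distinct} intervals
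$[k_i,l_i]$. Indeed, if $i'<i$, then $k_{i'}\geq l_i-1$, because
$a_{l_i-1}\geq2^{i-1}$. So if the step lies in the intervals with indices
$i'<i<i''$, then $l_i-1\leq k_{i'}\leq j$ and $k_i\geq l_{i''}-1\geq j$, and hence
$[k_i,l_i]=[j,j+1]$. This proves the claim.

Summing (\ref{eq:drop}) over the distinct intervals, we find that the sum of
$(z_m(s))_+^2$ over the non-survivors is at most $48(E_0-E_m)$. The same argument
applies to $-x$. Therefore
\[
\|Ax\|_2^2-\|D_AAx\|_2^2\leq96(E_0-E_m)\leq96(\|x\|_2^2-\|Ax\|_2^2).\qedhere
\]
\end{proof}

These two lemmas combine into a dichotomy. Put $\lambda=96/97$.

\begin{proposition}\label{prop:dichotomy}
Let $R\geq1$ and $1\leq N\leq n$ be integers. Every $B\in\cS_n$ satisfies at least
one of the following conditions:
\begin{enumerate}[(a)]
\item the off-diagonal entries of $B$ have modulus at most $20R/N$;
\item $\|Bx\|_2^2\leq\lambda^R\|x\|_2^2+4N\|x\|_\infty^2$ for all $x\in\RR^n$.
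\end{enumerate}
\end{proposition}
\begin{proof}
Coordinate projections and products that involve $Q$ satisfy (a). Both conditions
are preserved by multiplication with coordinate projections on either side, so we
may assume that $B$ is a word. Starting from $D_1$, cut its letters into
consecutive segments, each as short as possible subject to having fewer than $N$
survivors. There may be a remainder, which has at least $N$ survivors. Since
$P^2=P$, the matrix $B$ is the product of the corresponding words.

Suppose that there are at least $R$ segments, with words $A_1,A_2,\ldots$, and put
$y_0=x$ and $y_i=A_iy_{i-1}$. By Lemma~\ref{lem:l1}(a) we have
$\|y_i\|_\infty\leq2\|x\|_\infty$. So Lemma~\ref{lem:loss} gives
$\|y_i\|_2^2\leq\lambda\|y_{i-1}\|_2^2+(1-\lambda)4N\|x\|_\infty^2$. As
$\|Bx\|_2\leq\|y_R\|_2$, we obtain (b).

Otherwise, split off the last letter of each segment. This gives
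$B=A_r\cdots A_1$, where $r\leq2R$ and Lemma~\ref{lem:l1}(b) applies to every $A_i$.
In the identity
\[
B-D_B=\sum_{i=1}^rA_r\cdots A_{i+1}(A_i-D_{A_i})D_{A_{i-1}}\cdots D_{A_1}
\]
each summand has entries of modulus at most $10/N$, by Lemma~\ref{lem:l1}. This
proves (a).
\end{proof}

It follows that $\cS_n$ acts almost diagonally on vectors that are spread over many
scales.

\begin{lemma}\label{lem:scales}
Let $\Omega$ be a set, and let $\xi_1,\zeta_1,\xi_2,\zeta_2,\ldots$ be real unit
vectors in $\ell_2(\Omega)$ with finite, pairwise disjoint supports. For every
$\epsilon>0$ there is a finitely supported real sequence $(b_i)$ with $\sum b_i^2=1$
such that $x=\sum b_i\xi_i$ and $y=\sum b_i\zeta_i$ have the following property. For
all large $n$, and every identification of the union of their supports with a
subset of $[n]$, we have $\rho_n(x,y)\leq\epsilon$.
\end{lemma}
\begin{proof}
Fix $J$ with $7J^{-1/2}\leq\epsilon$ and $R$ with $\lambda^R\leq1/J$. Put $N_0=1$.
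For $j=1,\ldots,J$ in turn, let $I_j$ be a set of $N_{j-1}$ indices that have not
been used before, and put
\[
x_j=N_{j-1}^{-1/2}\sum_{i\in I_j}\xi_i,\qquad
y_j=N_{j-1}^{-1/2}\sum_{i\in I_j}\zeta_i,\qquad N_j=20RJM_j,
\]
where $M_j$ is the total size of the supports of $x_1,y_1,\ldots,x_j,y_j$. Let
$x=J^{-1/2}\sum_jx_j$ and $y=J^{-1/2}\sum_jy_j$.

Let $n\geq N_J$ and $B\in\cS_n$. Let $j$ be the least index in $[J]$ for which
Proposition~\ref{prop:dichotomy}(b) holds with $N=N_j$, and let $j=J$ if there is
none. Write $x=x'+J^{-1/2}x_j+x''$, where $x'$ and $x''$ collect the terms before and
after the $j$th, and decompose $y$ in the same way. The coordinates of $x''$ and
$y''$ have modulus at most $(JN_j)^{-1/2}$. Either $x''=0$ or (b) applies, so
$\|Bx''\|_2^2\leq5/J$. By Lemma~\ref{lem:l1}(a),
\[
|\ip{Bx'}{y''}|\leq4\|x'\|_1\|y''\|_\infty\leq4\big(M_j/(JN_j)\big)^{1/2}
\leq J^{-1/2}.
\]
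Finally, either $x'=0$ or (a) holds with $N=N_{j-1}$. In the latter case, as $x'$
and $y'$ are disjoint, $|\ip{Bx'}{y'}|\leq20RM_{j-1}/N_{j-1}=1/J$. The two remaining
terms $J^{-1/2}\ip{Bx_j}{y}$ and $J^{-1/2}\ip{Bx'}{y_j}$ have modulus at most
$J^{-1/2}$. Altogether $|\ip{Bx}{y}|\leq(\sqrt5+4)J^{-1/2}\leq\epsilon$.
\end{proof}

\subsection{The index}
Fix $\sigma\in(0,1)$ and a free ultrafilter $\cU$ on an infinite set of integers
$n\geq2$. Let $H$ be the Hilbert space ultraproduct of the complex spaces $\ell_2^n$,
and let $\Omega$ be the set theoretic ultraproduct of the sets $[n]$. Each
$\omega=(s_n)\in\Omega$ determines a vector $e_\omega=(e_{s_n})\in H$. These vectors
are orthonormal, and we denote their closed span by $H_1=\ell_2(\Omega)$. Its
orthogonal complement is
\[
H_0=\{(x_n)\in H\colon\lim\nolimits_\cU\|x_n\|_\infty=0\}.
\]

\begin{lemma}\label{lem:ultra}
Let $T$ be the operator on $H$ induced by matrices $T_n$ that are
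$(C,\sigma)$-dominated with respect to $\cS_n$, with $C$ independent of $n$. Then
$H_0$ and $H_1$ are invariant under $T$, and $T|_{H_1}$ differs from its diagonal by
a compact operator.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:l1}(a), both $\rho_n(x,e_s)$ and $\rho_n(e_s,x)$ are at most
$4\|x\|_\infty$. Treating real and imaginary parts separately, we get
$\ip{Tx}{e_\omega}=\ip{Te_\omega}{x}=0$ for all $x\in H_0$. This proves the first
assertion.

Let $L$ be $T|_{H_1}$ minus its diagonal, and suppose that $L$ is not compact. Then
there is $\eta>0$ such that outside any finite subset of $\Omega$ we can find real,
finitely supported vectors $u,v$ of norm at most $1$ with $|\ip{Lu}{v}|>4\eta$. Let
$W$ be a uniformly chosen subset of the union of their supports. The expectation of
$\ip{T(u\chi_W)}{v\chi_{\Omega\setminus W}}$ is $\ip{Lu}{v}/4$. So we can successively
choose vectors $\xi_i,\zeta_i$ as in Lemma~\ref{lem:scales} with
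$|\ip{T\xi_i}{\zeta_i}|>\eta$. Both sequences are weakly null. After passing to a
subsequence, there is a scalar $\mu$ with $|\mu|\geq\eta$ and
\[
\sum_{i,j}|\ip{T\xi_i}{\zeta_j}-\mu\delta_{ij}|\leq\eta/2 .
\]
The unit vectors $x,y$ provided by Lemma~\ref{lem:scales} then satisfy
$|\ip{Tx}{y}|\geq\eta/2$. On the other hand, finitely many distinct points of $\Omega$
have distinct representatives in $[n]$ for $\cU$-almost all $n$. So domination gives
$|\ip{Tx}{y}|\leq C\epsilon^\sigma$. For small $\epsilon$ this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nosplit}]
Suppose that there are $(C,\sigma)$-splittings $P_n=\sum_jt_j$ for infinitely many
$n\geq2$, and take $\cU$ on the set of these $n$. Put $U_\alpha=\sum_j\alpha_jt_j$ and
$\kappa=2C$, so that $\|U_\alpha\|\leq\kappa$. We first match all but boundedly many
unit vectors with distinct $t_j$.

Let $\eta=1/(12\kappa^2)$, and define
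\[
\phi_s(\alpha)=\ip{U_\alpha e_s}{e_s},\qquad
w_s(\alpha)=U_\alpha e_s-\phi_s(\alpha)e_s,\qquad
d_s^2=\EE\|w_s(\alpha)\|_2^2 .
\]
For each $n$ choose $\alpha$ so as to maximize the number of $s$ with
$\|w_s(\alpha)\|_2>\eta$. If these numbers tended to infinity along $\cU$, then the
operator induced by the chosen $U_\alpha$ would have infinitely many columns whose
off-diagonal part has norm at least $\eta$, contrary to Lemma~\ref{lem:ultra}. So they
are at most some $r_0$ for $\cU$-almost all $n$. Put $G_n=\{s\colon d_s\leq2\eta\}$.
Then
\[
3\eta^2(n-|G_n|)\leq\sum_{s\notin G_n}(d_s^2-\eta^2)\leq r_0\kappa^2 .
\]
We may therefore assume that $n-|G_n|=r$ does not depend on $n$.

Fix $s\in G_n$ and put $g_j=\ip{t_je_s}{e_s}$, so that
$\phi_s(\alpha)=\sum_j\alpha_jg_j$ and $d_s^2=\sum_j\|t_je_s-g_je_s\|_2^2$. From
$U_\alpha^2=P_n$ we get $\kappa^2\|U_\alpha e_s\|_2^2\geq\|P_ne_s\|_2^2\geq1/2$. Hence
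\[
\sum_j|g_j|^2=\EE\|U_\alpha e_s\|_2^2-d_s^2\geq\frac1{4\kappa^2}.
\]
Moreover,
$\phi_s(\alpha\beta)-\phi_s(\alpha)\phi_s(\beta)=\ip{U_\beta w_s(\alpha)}{e_s}$.
Taking second moments, we find that
\[
\sum_j|g_j|^2|1-g_j|^2\leq\sum_{i,j}|\delta_{ij}g_j-g_ig_j|^2\leq\kappa^2d_s^2 .
\]
So there is $j=j(s)$ with $|1-g_j|\leq2\kappa^2d_s$, and for this index
\begin{equation}\label{eq:match}
\|t_{j(s)}e_s-e_s\|_2\leq3\kappa^2d_s\leq1/2 .
\end{equation}
A one dimensional subspace cannot be within distance $1/2$ of two orthonormal
vectors. Thus $s\mapsto j(s)$ is injective.

Define $V_ne_s=t_{j(s)}e_s$ for $s\in G_n$, and $V_ne_s=0$ otherwise. Then
$V_n=\EE\,U_\alpha M_\alpha$, where $M_\alpha$ is the multiplier with entries
$\alpha_{j(s)}$ on $G_n$ and $0$ elsewhere. Since $M_\alpha$ is a difference of two
coordinate projections, $V_n$ is $(2C,\sigma)$-dominated. For $x$ supported in $G_n$,
injectivity and (\ref{eq:match}) give
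\[
\kappa^2\|V_nx\|_2^2\geq\EE\|U_\alpha V_nx\|_2^2
=\sum_{s\in G_n}|x(s)|^2\|t_{j(s)}e_s\|_2^2\geq\|x\|_2^2/4 .
\]
So exactly $r$ singular values of $V_n$ are zero, and the others are at least
$1/(2\kappa)$. The same is true for $V_n^*$. For the induced operator $V$ on $H$ it
follows that $\dim\ker V=\dim\ker V^*=r$. Here $\ker V$ is spanned by $r$ of the
vectors $e_\omega$, so it lies in $H_1$.

By (\ref{eq:match}), all but $r$ diagonal entries of $V|_{H_1}$ have modulus at least
$1/2$. Lemma~\ref{lem:ultra} now shows that $H_1$ reduces $V$ and that $V|_{H_1}$ is a
Fredholm operator of index zero. Hence $\ker V^*\cap H_1$ has dimension $r$, which
means that $\ker V^*\subset H_1$. But the range of $V_n$ lies in the range of $P_n$.
So $\ker V^*$ contains the unit vector $(n^{-1/2}\one)$, which belongs to $H_0$. This
contradiction completes the proof.
\end{proof}

\section{Conclusions}\label{sec:5}
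By Theorem~\ref{thm:nosplit} we can choose $n_m\geq2$ such that
$(P_{n_m},\cS_{n_m})$ does not $(m,3^{-m})$-split. Each of these semigroups contains
both $P_{n_m}$ and $Q_{n_m}$. Theorem~\ref{thm:transfer} therefore gives our main
result.

\begin{theorem}\label{thm:main}
Let $\KK=\RR$ or $\KK=\CC$. There are a Banach space $X$ over $\KK$ with a basis, and
an averaging projection $Q$ on $X$, with the following properties.
\begin{enumerate}[(i)]
\item For every $\theta\in[0,1)$ there is an equivalent uniformly convex and uniformly
smooth norm on $X$ in which the basis is $\Gamma_\theta$-unconditional, hence
1-suppression unconditional, and $\|Q\|=\|I-Q\|=1$.
\item The range $\ker Q$ of $I-Q$ fails DPR local unconditional structure. In
particular, it has no unconditional basis and is not isomorphic to a Banach lattice.
\end{enumerate}
\end{theorem}

For complex scalars, the theorem of Kalton and Wood shows that $\theta=1$ cannot be
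allowed. The next proposition shows the same for real scalars.

\begin{proposition}\label{prop:endpoint}
If $X$ has a 1-unconditional basis and $Q$ is an averaging projection with
$\|I-Q\|\leq1$, then $\ker Q$ is isomorphic to the closed span of a subset of the
basis.
\end{proposition}
\begin{proof}
Let $\cP$ be any refinement of the partition that defines $Q$, with averaging
projection $Q_\cP$. On the span of finitely many blocks consider the contractions
$D(I-Q)D$, where $D$ runs through the sign changes that are constant on the members of
$\cP$. They are Euclidean orthogonal projections, and the intersection of their ranges
is $\ker Q_\cP$. So the powers of their average converge to $I-Q_\cP$. It follows that
$\|Q_\cP\|\leq2$ on $X$.

Now split each block $B$ into sets $B_1,\ldots,B_m$, with $m$ depending on $B$, such that
$|B_1|=1$, $|B_k|\leq|B_{k+1}|\leq6|B_k|$ and $|B_m|\geq|B|/2$. If
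$2^{m-1}\leq|B|<2^m$, one can take sizes $1,1,2,4,\ldots$ and add the remaining points
to $B_m$. Let $\cP$ be the resulting partition. Let $S_+x$ be zero on $B_1$, and equal
on $B_{k+1}$ to the mean of $x$ over $B_k$. Let $S_-x$ be zero on $B_m$, and equal on
$B_k$ to the mean of $x$ over $B_{k+1}$. Separate odd and even $k$, and use the
partitions in which $B_k$ and $B_{k+1}$ are merged. This expresses each of $S_+$ and
$S_-$ as a sum of two operators $MQ_{\cP'}D$, with bounded multipliers $M$ and $D$. So
both are bounded.

Let $X_0$ consist of the vectors that vanish on every $B_1$, and let $X_1$ consist of
those with mean zero on every $B_m$. Then $I-Q_\cP+S_+$ maps $X_1$ onto $X_0$, with
inverse $I-Q_\cP+S_-$. Also, $I-Q$ maps $X_1$ onto $\ker Q$, with inverse $I-QM$, where
$M$ is the multiplier equal to $|B|/|B_m|$ on each $B_m$ and to $0$ elsewhere.
\end{proof}

Thus, for averaging projections $Q$ with $I-Q$ contractive, a
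$\Gamma_\theta$-unconditional basis guarantees an unconditional basis in $\ker Q$
precisely when $\theta=1$.

It remains open whether the range of an arbitrary contractive projection on a real
space with a 1-unconditional basis has an unconditional basis. By
Theorem~\ref{thm:main}, a positive answer cannot rest on the contractivity of the
multipliers with values in $[-\theta,1]$ for any $\theta<1$, even in uniformly convex
spaces. In the other direction, Theorem~\ref{thm:transfer} allows the semigroups to
contain all sign changes. A negative answer would therefore follow from the existence,
for every $C$ and $\sigma$, of a real orthogonal projection $P$ that does not
$(C,\sigma)$-split with respect to the semigroup generated by $P$ and the diagonal
matrices with entries in $\{-1,0,1\}$.

\end{document}
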